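\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry,url}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A_{\mathrm f}}\newcommand{\HH}{\mathfrak H}
\newcommand{\D}{\mathbb D}\newcommand{\dd}{\mathfrak d}\newcommand{\OO}{\mathscr O}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\jet}{jet}\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Complex multiplication for lifted higher Green's functions}
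\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Mellit's conjecture that the complex lifts of higher Green's functions take logarithms of algebraic numbers as their CM values, and we extend it to every weight and level. After multiplication by one integer that does not depend on the CM points, the normalized values exponentiate to elements of class fields that obey Shimura's reciprocity law.
\end{abstract}
\maketitle
{\footnotesize\setcounter{tocdepth}{2}\tableofcontents}

\section{Introduction}

Fix positive integers $j$ and $N$, and let $R_N$ be the ring of integral matrices $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with $N\mid c$. Let
\[
f_0(\tau)=\sum_{m\ge1}c_me^{-2\pi im\tau}+O(1),\qquad c_m\in\Q,
\]
be a modular form of weight $-2j$ on $\Gamma_0(N)$ whose only pole is the cusp $\infty$. By Serre duality, the finite sequences $(c_m)$ that occur are the linear relations among Fourier coefficients of cusp forms of weight $2j+2$. With $Q_j$ the Legendre function of the second kind, the \emph{higher Green's function} attached to $f_0$ is
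\begin{equation}\label{eq:G}
G(z_1,z_2):=-\sum_{m\ge1}c_mm^j\sum_{\substack{\gamma\in R_N\\ \det\gamma=m}}
Q_j\left(1+\frac{|z_1-\gamma z_2|^2}{2\im z_1\im\gamma z_2}\right).
\end{equation}
We call $(z_1,z_2)\in\HH^2$ \emph{regular} if $z_1\ne\gamma z_2$ whenever $c_{\det\gamma}\ne0$. For a CM point $z_i$, we write $q_i$ for the primitive, positive definite, integral quadratic polynomial vanishing at $z_i$, and $D_i$ for its discriminant.

Gross--Zagier \cite[\S V.4]{GZ} and Gross--Kohnen--Zagier \cite[\S V.1]{GKZ} conjectured that at a regular pair of CM points,
\begin{equation}\label{eq:GZ}
|D_1D_2|^{j/2}G(z_1,z_2)=\frac1\kappa\log|\alpha|,\qquad \alpha\in\overline\Q{}^\times,\ \kappa\in\Z_{>0}.
\end{equation}
After work of Zhang \cite{Zhang}, Mellit \cite{Mellit}, Viazovska \cite{Viazovska}, and Bruinier--Ehlen--Yang \cite{BEY}, this was proved by Li \cite{Li} and Bruinier--Li--Yang \cite{BLY}. The denominator $\kappa$ obtained there depends on the CM points \cite[Remark 1.3]{BLY}.

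Formula \eqref{eq:GZ} sees only the modulus of $\alpha$. Mellit \cite{Mellit} found an analytic candidate for its argument, which we now describe. For functions of one variable, put
\begin{equation}\label{eq:bracket}
\{\varphi,\psi\}:=\sum_{a=0}^{2j}(-1)^a\varphi^{(a)}\psi^{(2j-a)}.
\end{equation}
On polynomials of degree at most $2j$, this is a constant, and it is the invariant pairing for the action of weight $-2j$. Given a CM point $z_2$, set $q_\gamma(z):=(a-cz)^2q_2(\gamma^{-1}z)$. An \emph{Eichler lift} at $z_2$ is a multivalued holomorphic function $J$ on the complement of a discrete set in $\HH$ with three properties:
\begin{itemize}
\item[(E1)] near each $w\in\HH$, the difference $J(z)-\sum_{\gamma z_2=w}c_{\det\gamma}\,q_\gamma(z)^j\log(z-w)$ is holomorphic, where $\gamma\in R_N$ has positive determinant;
\item[(E2)] the \emph{periods} of $J$, namely the differences between branches of $J|_{-2j}\gamma$ and of $J$ for $\gamma\in\Gamma_0(N)$, are polynomials of degree at most $2j$ with coefficients in $2\pi i\Q$;
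\item[(E3)] the meromorphic modular form $J^{(2j+1)}$ vanishes at the cusps.
\end{itemize}
Such a lift exists and is unique up to polynomials as in (E2). The \emph{lifted value}
\begin{equation}\label{eq:Ghat}
\widehat G(z_1,z_2):=\frac{\{J,q_1^j\}(z_1)}{(j!)^2|D_1D_2|^{j/2}}\ \in\ \C\big/2\pi i|D_1D_2|^{-j/2}\Q
\end{equation}
has real part $G(z_1,z_2)$. (Mellit's normalization is half of ours.) For groups without cusp forms of weight $2j+2$, Mellit conjectured that $|D_1D_2|^{j/2}\widehat G$ is a logarithm of an algebraic number \cite[Conjecture (2)]{Mellit}. He proved this for $N=j=1$ and $z_2=i$. Sakharova \cite{Sakharova} has recently treated level $1$ when $z_2=(1+i\sqrt d)/2$, $3<d\equiv3\pmod4$, and the class of $q_1$ is its own inverse.

We prove the conjecture in full, and we remove the assumption on cusp forms. More precisely, there is an integer $M\ge1$, depending on $f_0$ alone, such that
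\begin{equation}\label{eq:main}
\alpha(z_1,z_2):=\exp\big[M|D_1D_2|^{j/2}\widehat G(z_1,z_2)\big]
\quad\text{satisfies}\quad
\alpha(z_1,z_2)^\sigma=\alpha(z_1^\sigma,z_2^\sigma)
\end{equation}
for every regular CM pair and every automorphism $\sigma$ of $\C$ fixing $\sqrt{D_1}$ and $\sqrt{D_2}$ (Theorem \ref{thm:modular}). For $N=1$, this places $\alpha$ in the compositum of two ring class fields. Taking real parts, we find that one denominator $\kappa$ serves for all CM points in \eqref{eq:GZ}. Our proof does not use \eqref{eq:GZ}.

In \S\ref{sec:BE}, we construct multivalued holomorphic functions on orthogonal domains whose singularities are prescribed by weakly holomorphic modular forms. They can be evaluated on Hodge classes, and \eqref{eq:Ghat} is one such value.

In \S\ref{sec:rec}, we prove a reciprocity law for all such values at CM points. The failure of reciprocity is measured by a defect in a $\Q$-vector space. The defect does not change when a CM point moves along a Shimura subvariety on which the class stays Hodge. In large dimension, there are enough subvarieties to link any two CM points of the same kind. On the other hand, two unimodular lattices of rank $24$ turn a single defect into a difference of defects at two such points, so the defect is zero.

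In \S\ref{sec:GM}, we return to modular curves and deduce \eqref{eq:main}.

Three earlier ideas enter the argument. Li \cite{Li} compared two CM values of a real Green's function by placing both points on a Shimura variety over a totally real field. Borcherds \cite[\S8]{B98} used a pair of unimodular lattices to raise the dimension. Transporting a statement about $\Aut(\C)$ along a connected family is the method of Deligne \cite{D82}. The view of $G$ as a period of an extension of Hodge structures is developed by Mellit \cite{Mellit}, Brown--Fonseca \cite{BF}, and Doran--Kerr \cite{DK}, who obtain geometric proofs of \eqref{eq:GZ} in weight $4$ on certain curves of genus zero. We construct no algebraic cycles.

\section{Borcherds--Eichler integrals}\label{sec:BE}

Fix an integer $r\ge1$. Let $(V,Q)$ be a rational quadratic space of signature $(n,2)$, $n\ge1$, with $(x,x)=2Q(x)$. The domain
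\[
\D=\D(V):=\{[Z]\in\mathbb P(V_\C)\mid Q(Z)=0,\ (Z,\overline Z)<0\}
\]
has two components, and its points are the oriented negative planes in $V_{\mathbb R}$. A positive rational line $\ell=\Q\lambda$ cuts out a hypersurface $\D_\ell=\D_\lambda$, and $x_\ell$ denotes any local equation of it. Let $\OO(r)$ be the sheaf of holomorphic functions of $Z$ that are homogeneous of degree $r$. Let $P=P(V)$ be the $\Q$-span of the sections $(\lambda,Z)^r$, $\lambda\in V$.

Write $\mathscr M(V)$ for the space of weakly holomorphic modular forms of weight $1-\frac n2-r$, with rational Fourier coefficients, for the dual Weil representation of some even lattice $L\subset V$. The $m$-th coefficient $c_f(m,\cdot)$ of such a form is a function on $L'/L$, which we view as a Schwartz function on $V\otimes\A$. Thus $\SO(V)(\A)$ acts on $\mathscr M(V)$. For positive vectors $\lambda$ and positive lines $\ell$, put
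\[
c_f(\lambda):=c_f(-Q(\lambda),\lambda),\qquad
\rho_\ell(f):=\sum_{0\ne\lambda\in\ell}c_f(\lambda)(\lambda,Z)^r\in P .
\]
The union $\mathscr Z(f)$ of the $\D_\ell$ with $\rho_\ell(f)\ne0$ is locally finite.

\begin{theorem}[Borcherds--Eichler integrals]\label{thm:BE}
Let $n\ge5$ and $f\in\mathscr M(V)$. There is exactly one section $I_f$ of $\OO(r)/2\pi iP$ over $\D\smallsetminus\mathscr Z(f)$ that is invariant under some arithmetic subgroup of $\SO(V)$ and has the form
\begin{equation}\label{eq:local}
I_f=\sum_{\ell\perp z}\rho_\ell(f)\log x_\ell+(\text{holomorphic})
\end{equation}
near every $z\in\D$. In particular, $f\mapsto I_f$ is linear and commutes with isometries.
\end{theorem}

\begin{remark}
For $r=0$, formula \eqref{eq:local} would describe the logarithm of a Borcherds product \cite{B98}. Functions of this shape occur in string theory as prepotentials \cite{HM,AFP}. On $\HH^2$ in level $1$, they also underlie \cite{Sakharova}.
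\end{remark}

We prove the theorem in \S\ref{subsec:cousin}, define values of $I_f$ in \S\ref{subsec:jets}, and treat small $n$ in \S\ref{subsec:stab}.

\subsection{Funke--Millson classes and a Cousin problem}\label{subsec:cousin}
Let $n\ge5$, let $\D^+$ be a component of $\D$, and let $\Gamma$ be a neat congruence subgroup that preserves $\D^+$ and $L$ and acts trivially on $L'/L$. Put $X:=\Gamma\backslash\D^+$. We use two known results.
\begin{itemize}
\item Since $\Gamma$ is a lattice in a simple group of real rank $2$, we have $H^1(\Gamma,P)=0$ \cite[Chapter IX]{Margulis}. Also $H^0(\Gamma,P)=0$, by Zariski density.
\item The cycles with coefficients $\D_\lambda\otimes(\lambda,Z)^r$ have classes in $H^2(X,P)$. By Funke--Millson \cite{FM}, the series
\[
\sum_{\lambda\in\Gamma\backslash(\mu+L),\ Q(\lambda)>0}\big[\D_\lambda\otimes(\lambda,Z)^r\big]e^{2\pi iQ(\lambda)\tau},\qquad\mu\in L'/L,
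\]
are the components of a cusp form of weight $1+\frac n2+r$ for the Weil representation of $L$.
\end{itemize}

\begin{lemma}[Analytic vanishing]\label{lm:van}
Every holomorphic torsor under $\OO(r)$ on $X$ has exactly one section.
\end{lemma}
\begin{proof}
A power of $\OO(-1)$ embeds the Baily--Borel compactification of $X$ in projective space, and the boundary has dimension at most $1$. Call a smooth linear section of codimension $2$ that misses the boundary a \emph{slice}. On a slice, $H^0$ and $H^1$ of $\OO(r)$ vanish by Kodaira's theorem, so the torsor has a unique section there. If two slices pass through $x$, they share a compact curve through $x$, because $n-4\ge1$. Since $\OO(r)$ has negative degree on that curve, the two sections agree at $x$.

Given $x$, choose general linear forms $h_1,\dots,h_n$ vanishing at $x$, and $h_0$ with $h_0(x)\ne0$. The ratios $h_a/h_0$ are local coordinates. By Bertini's theorem, $h_a-\epsilon h_0=h_b-\epsilon'h_0=0$ is a slice for $a\ne b$ and small $\epsilon,\epsilon'$. Hence the sections on slices define a section on all of $X$, which is holomorphic in each coordinate separately. Hartogs' theorem finishes the proof.
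\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BE}]
Let $S\subset X$ be the image of $\mathscr Z(f)$, and let $S^\circ$ be its smooth locus. Consider the residue sequence
\begin{equation}\label{eq:gysin}
H^1(X,P)\to H^1(X\smallsetminus S,P)\to H^0(S^\circ,P)\to H^2(X,P).
\end{equation}
The $\rho_\ell(f)$ define an element of the third group. Its image in $H^2(X,P)$ is the constant term of the pairing of $f$ with the Funke--Millson series. That pairing is weakly holomorphic of weight $2$ and level $1$, so its constant term is zero, as in \cite{B99}. Hence there is a torsor $\mathscr T$ under $2\pi iP$ on $X\smallsetminus S$ with monodromy $2\pi i\rho_\ell(f)$ around $\D_\ell$.

Consider the sheaf on $X$ of $2\pi iP$-equivariant maps $\mathscr T\to\OO(r)$ of the form \eqref{eq:local}. It has local sections, because the first homology of a small ball minus $S$ is generated by meridians. So it is a torsor under $\OO(r)$, and Lemma \ref{lm:van} supplies $I_f$.

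The difference of two solutions is represented by a holomorphic section $\varphi$ on the simply connected $\D^+$. After shrinking $\Gamma$, the map $\gamma\mapsto\gamma\varphi-\varphi$ is a cocycle in $2\pi iP$. It is a coboundary, so we may take $\varphi$ invariant. Then $\varphi=0$ by Lemma \ref{lm:van}.
\end{proof}

\subsection{Jets and Hodge classes}\label{subsec:jets}
The dual of $P$ is the space of rational harmonic polynomials $v$ of degree $r$ on $V$, through $\langle(\lambda,Z)^r,v\rangle=v(\lambda)$. We call $v$ a \emph{Hodge class at $z$} if it is invariant under the rotations of the negative plane $z$. We write $\jet$ for the $r$-jet of a section of $\OO(r)$.

\begin{lemma}[Evaluation on Hodge classes]\label{lm:jet}
\textup{(a)} Every $r$-jet at $z$ is the jet of some $p\in P_\C$. If $v$ is a Hodge class at $z$, then $\langle p,v\rangle$ depends only on that jet.

\textup{(b)} Near any $z\in\D$, the jets of $I_f$ are represented by a $P_\C$-valued function
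\begin{equation}\label{eq:nu}
\nu=\sum_{\ell\perp z}\rho_\ell(f)\log x_\ell+(\text{holomorphic}).
\end{equation}
\end{lemma}
\begin{proof}
(a) Take $e\in z$ and $e'\in\overline z$ with $(e,e')=1$, and use the chart $Z=e+y-Q(y)e'$, where $y\perp e,e'$. Then $P_\C$ is spanned by the $y^\beta Q(y)^b$ with $|\beta|+b\le r$. It is graded by the degree in $y$, and it contains all polynomials of degree at most $r$. The rotations act on the part of degree $k$ with weight $\pm(k-r)$. So $v$ kills every part of degree $k>r$.

(b) For $0\le a\le r$, we have
\[
\frac{d^a}{dx^a}(x^r\log x)=\frac{r!\,x^{r-a}}{(r-a)!}\Big(\log x+\sum_{k=r-a+1}^r\frac1k\Big).
\]
Therefore
\begin{equation}\label{eq:eps}
\varepsilon_\ell:=\jet(\rho_\ell\log x_\ell)-\jet(\rho_\ell)\log x_\ell
\end{equation}
is holomorphic, and along $\D_\ell$ it equals $(1+\frac12+\dots+\frac1r)\jet(\rho_\ell)$. By (a), holomorphic sections of the jet bundle lift locally to $P_\C$.
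\end{proof}

For a germ $\varphi$ at $z$, we write $\langle\varphi,v\rangle_z$ for the number in (a).

\subsection{Niemeier--Leech stabilization}\label{subsec:stab}
The lattice $\Lambda_1=E_8^3$ and the Leech lattice $\Lambda_2$ belong to the same genus, so we may place both in one rational space $W$. Their theta series differ by $720\Delta$. For $f\in\mathscr M(V)$, set
\[
V^\sharp:=V\oplus W,\qquad f_i:=\frac f{720\Delta}\otimes\mathbf 1_{\widehat\Lambda_i}\in\mathscr M(V^\sharp),\qquad f^\sharp:=f_1-f_2 .
\]
Polynomials on $V$ will be regarded as polynomials on $V^\sharp$. A superscript $+$ marks the isometries that preserve the components of $\D$.

\begin{lemma}[Stabilization]\label{lm:stab}
\textup{(a)} Delete the terms with $\ell\subset W$ from the local expressions of $I_{f^\sharp}$, and restrict to $\D(V)$. The result satisfies \eqref{eq:local} for $f$, and equals $I_f$ if $n\ge5$. A function \eqref{eq:nu} for $f^\sharp$ restricts, through $P(V^\sharp)\to P(V)$, to one for this section.

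\textup{(b)} There is $\gamma\in\SO(V^\sharp)(\Q)^+$ with $f_2=\gamma f_1$.
\end{lemma}
\begin{proof}
(a) A vector $\lambda+\mu\in V\oplus W$ orthogonal to a point of $\D(V)$ has $\lambda=0$ or $Q(\lambda)>0$. For $\ell\subset W$, the section $\rho_\ell(f^\sharp)$ vanishes on $\D(V)$, so the recipe does not depend on the choice of $x_\ell$ or of its logarithm. For positive $\lambda$, the identity between theta series gives $\sum_{\mu\in W}c_{f^\sharp}(\lambda+\mu)=c_f(\lambda)$. This proves \eqref{eq:local}, and uniqueness applies when $n\ge5$. The last assertion holds because, for $\ell\subset W$, the jet $\varepsilon_\ell$ in \eqref{eq:eps} restricts to zero.

(b) We have $f_2=gf_1$ for some $g\in\SO(W)(\A)$. The stabilizer of $f_1$ in $\SO(V^\sharp)(\A)$ is open. It contains $\SO(\widehat\Lambda_1)$, whose spinor norms include $\widehat\Z^\times$. By strong approximation for $\operatorname{Spin}(V^\sharp)$, we can write $g=\gamma k$ with $\gamma\in\SO(V^\sharp)(\Q)^+$ and $kf_1=f_1$.
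\end{proof}

For $n<5$, we take (a) as the definition of $I_f$.

\section{Shimura reciprocity for Borcherds--Eichler integrals}\label{sec:rec}

Let $E\subset\C$ be a CM field with maximal real subfield $F$. Choose a negative $b\in F$ whose other conjugates are positive, and let $T$ be the space $E$ with the form $\tr_{F/\Q}(bx\overline x)$. An isometric embedding $\iota:T\to V$ determines a point $z_\iota\in\D$, the image of the line in $T_\C$ on which $E$ acts through its inclusion in $\C$. All CM points of $\D$ arise in this way \cite{Zarhin}. The torus $E^1$ of elements of relative norm $1$ acts on $V$ through $\iota$, trivially on $\iota(T)^\perp=V\cap z_\iota^\perp$.

The Shimura variety
\[
X_K:=\SO(V)(\Q)\backslash\D\times\SO(V)(\A)/K
\]
has a canonical model over $\Q$. For $\sigma\in\Aut(\C/E)$, the reciprocity map of the torus gives an element $s_\sigma\in E^1(\A)$, independent of $\iota$, such that
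\begin{equation}\label{eq:shimura}
\sigma[z_\iota,1]=[z_\iota,\iota(s_\sigma)].
\end{equation}
This holds on $X_K$ and on the Shimura variety of any intermediate subdatum \cite{D79}.

Suppose that $K$ fixes $f$. An \emph{integral structure} for $f$ consists of a $K$-stable $\widehat\Z$-lattice $\widehat P\subset P\otimes\A$ and, for each $g\in\SO(V)(\A)$, a lift $I_{f,g}$ of $I_{gf}$ to a section of
\[
\OO(r)/2\pi iP_g,\qquad P_g:=P\cap g\widehat P.
\]
We require that $I_{f,g}$ depend only on $gK$, and that $I_{f,\gamma g}=\gamma I_{f,g}$ for $\gamma\in\SO(V)(\Q)$. Integral structures exist, because $X_K$ minus the singular divisor has finitely many components, each with finitely generated orbifold fundamental group. Any two agree after $\widehat P$ is enlarged.

\begin{theorem}[Reciprocity law]\label{thm:rec}
Let $f\in\mathscr M(V)$ be fixed by $K$. There is an integral structure for $f$ with the following property. For every CM point $z=z_\iota\notin\mathscr Z(f)$, every Hodge class $v$ at $z$ with $\langle\widehat P,v\rangle\subset\widehat\Z$, and every $\sigma\in\Aut(\C/E)$,
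\begin{equation}\label{eq:rec}
\sigma\big(\exp\langle I_{f,1},v\rangle_z\big)=\exp\langle I_{f,\iota(s_\sigma)},v\rangle_z .
\end{equation}
In particular, $\exp\langle I_{f,1},v\rangle_z$ lies in the maximal abelian extension of $E$.
\end{theorem}

We define the defect of \eqref{eq:rec} in \S\ref{subsec:defect}, connect CM points in \S\ref{subsec:chain}, and show that the defect vanishes in \S\ref{subsec:kill}. Until the last paragraph of this section, $n\ge5$ and $K$ is neat.

\subsection{Kummer torsors and the defect}\label{subsec:defect}
Let $X_K^\circ$ be the complement in $X_K$ of the images of all $\mathscr Z(gf)\times\{g\}$. It is defined over $\Q$. For $m\ge1$, let $K(m)$ be the kernel of the action of $K$ on $\widehat P/m$. The $K$-module $\widehat P/m$ defines an \'etale sheaf $\mathscr P_m$ on the canonical model of $X_K$, which is constant on $X_{K(m)}$.

The branches of $I_{f,g}$ modulo $2\pi imP_g$ form a finite covering $B_m$ of $X^\circ_K(\C)$, algebraic by the Riemann existence theorem. It is a torsor under $\mathscr P_m\otimes\mu_m$, where $p\otimes e^{2\pi i/m}$ acts by adding $2\pi i\,gp$.

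\begin{lemma}[Galois action on branches]\label{lm:galois}
After one enlargement of $\widehat P$, each $\sigma\in\Aut(\C)$ lifts uniquely to a $\sigma$-semilinear automorphism of the projective system of torsors $(B_m)$. Uniqueness persists over any dense open subset defined over $\Q$.
\end{lemma}
\begin{proof}
The deleted divisor is a union of images of maps $[z,h]\mapsto[z,hg]$ from the Shimura varieties of spaces $\ell^\perp$. These maps are defined over $\Q$. Since $h\in\SO(\ell^\perp)(\A)$ fixes $\ell$, the residue of $B_m$ pulls back, at infinite level, to the constant section $g^{-1}\rho_\ell(gf)$ of $\widehat P/m$. So the residues are fixed by $\sigma$.

By the integral form of \eqref{eq:gysin}, the class $\sigma[B]-[B]$ comes from $\varprojlim H^1(X_K(\C),\mathscr P_m\otimes\mu_m)$. This group is finite, because $H^1(\Gamma,P)=0$. If $M_1$ is its exponent, replacing $\widehat P$ by $M_1^{-1}\widehat P$ makes $[B]$ invariant under every $\sigma$. The lifts of $\sigma$ to $B_m$ then form nonempty finite sets. Their inverse limit is nonempty, and it is a torsor under $\varprojlim H^0(\mathscr P_m\otimes\mu_m)$. The latter vanishes on any dense open subset, because $H^0(\Gamma,P)=0$.
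\end{proof}

By uniqueness, this action is compatible with shrinking $K$, enlarging $\widehat P$, adding forms, and applying isometries.

From now on, fix $T$, $\sigma\in\Aut(\C/E)$, and $s_\sigma$. Let $z=z_\iota$ and $g=\iota(s_\sigma)$. We allow $z\in\mathscr Z(f)$. Let $v$ be a Hodge class at $z$ with $\langle\widehat P,v\rangle\subset\widehat\Z$. The Galois conjugates of the cocharacter that rotates $z$ generate $E^1$, so $E^1$ fixes $v$. Put $e_\ell:=\langle\rho_\ell(f),v\rangle\in\Z$ for $\ell\perp z$. Only finitely many $e_\ell$ are nonzero, and only those lines are considered below.

Choose generators $\lambda_\ell\in\ell$, and let $S_\ell\subset X_K$ be the image of the Shimura variety of $\ell^\perp$. This divisor is defined over $\Q$. By Witt's theorem, its pullback to $\D\times\{h\}$ is
\begin{equation}\label{eq:Sl}
\sum_{\lambda\in V\cap hK\lambda_\ell}\D_\lambda ,
\end{equation}
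provided that $-\lambda_\ell\notin K\lambda_\ell$. Shrink $K$ so that $\lambda_\ell$ is the only vector of $V\cap K\lambda_\ell$ orthogonal to $z$. Choose a rational function $t$ on $X_K$, defined over $\Q$, with $\dv t=\sum e_\ell S_\ell$ near $[z,1]$. The same equality then holds near $[z,g]$.

With $\nu$ as in \eqref{eq:nu}, the function $\exp\langle\nu,v\rangle/t$ is holomorphic and nonzero near $(z,1)$ and $(z,g)$. On $X_{K(m)}$, push $B_m$ out along $\langle\cdot,v\rangle:\widehat P/m\to\Z/m$, and divide by the torsor of $m$-th roots of $t$. Extend the resulting $\mu_m$-torsor $\mathscr K_m$ over the largest open set where it is unramified. It carries an action of $\sigma$. On $\D\times\{h\}$ with $hv=v$, it is locally the covering on which
\[
w_m:=\exp\big(\langle\nu,v\rangle/m\big)\big/t^{1/m}
\]
is single-valued. In particular, $\mathscr K_m$ is defined at $[z,1]$ and $[z,g]$. Over points where $v$ is a Hodge class, $w_m$ is independent of the choice of $\nu$, by Lemma \ref{lm:jet}(a).

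For points $\xi_m\in\mathscr K_m$ above $[z,1]$, define the \emph{defect}
\[
\dd(\iota,v;f):=\left(\frac{\sigma(w_m(\xi_m))}{w_m(\sigma\xi_m)}\right)_{m\ge1}\in\Omega:=\varprojlim_m\C^\times ,
\]
where the limit is taken along power maps. The defect does not depend on the $\xi_m$. Nor does it depend on $t$: two choices differ by a $\Q$-rational unit $u$ at $[z,1]$, and the tautological function on the torsor of $m$-th roots of $u$ commutes with $\sigma$.

The group $\Omega$ is a $\Q$-vector space, and we write it additively. The defect is additive in $v$ and $f$, and is unchanged by shrinking $K$ or enlarging $\widehat P$. So it extends to all rational Hodge classes. For every isometry $\gamma$, transport of structure gives
\begin{equation}\label{eq:transport}
\dd(\gamma\iota,\gamma v;\gamma f)=\dd(\iota,v;f).
\end{equation}

\begin{lemma}[Stability of the defect]\label{lm:dstab}
We have $\dd(\iota,v;f)=\dd(\iota,v;f^\sharp)$.
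\end{lemma}
\begin{proof}
Take data $K^\sharp,\widehat P^\sharp$ for $f^\sharp$. Let $K=K^\sharp\cap\SO(V)(\A)$, and let $\widehat P$ be the image of $\widehat P^\sharp$. By Lemma \ref{lm:stab}(a), the integral structure for $f^\sharp$ restricts to one for $f$.

The pushout of $B_m^\sharp$ along $\widehat P^\sharp/m\to\widehat P/m$ is unramified along $\D_\ell\times\{h\}$ for $\ell\subset W$ and $h\in\SO(V)(\A)$. So it can be pulled back to a dense open subset of $X_{K\cap K^\sharp(m)}$, where it becomes $B_m$. The induced action of $\sigma$ commutes with $K$, so it is the action of Lemma \ref{lm:galois}, by uniqueness. Since $e_\ell=0$ for $\ell\subset W$, a function $t$ for $f^\sharp$ restricts to one for $f$. By Lemma \ref{lm:stab}(a), the two functions $w_m$ then agree.
\end{proof}

An \emph{$F$-subspace} of $V$ is a nondegenerate subspace $U$ with a self-adjoint action of $F$. It has a unique $F$-valued quadratic form $Q_F$ with trace $Q$. Call $\iota$ and $\iota'$ \emph{adjacent through $U$} if $\dim_FU\ge5$, both are $F$-linear maps into $U$, and $z_\iota,z_{\iota'}$ lie in the same component of $\D$. Then $Q_F$ has two negative squares at the given real place of $F$ and is positive definite at the others. Let $\SO_F(U)$ act trivially on $U^\perp$.

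\begin{proposition}[Rigidity]\label{prop:rigid}
If $\iota,\iota'$ are adjacent through $U$ and $v$ is fixed by $\SO_F(U)$, then $\dd(\iota,v;f)=\dd(\iota',v;f)$.
\end{proposition}
\begin{proof}
Write $z,z'$ for the two points, and let $\ell$ run over the lines orthogonal to either of them with $e_\ell\ne0$. Shrink $K$ so that no vector of $V\cap K\lambda_\ell$ other than $\lambda_\ell$ is orthogonal to $z$ or $z'$. Choose one $t$ whose divisor is $S:=\sum e_\ell S_\ell$ near both points.

Let $Y$ be the Shimura variety of $\operatorname{Res}_{F/\Q}\SO_F(U)$ at the induced level, with domain $\D(U)$. Both $Y$ and the map $Y\to X_K$ are defined over $F$. One component $Y_1$ contains $[z,1]$ and $[z',1]$. Put $Y_2=\sigma Y_1$. The class $v$ is Hodge on all of $\D(U)$. Hence $\exp\langle\nu,v\rangle/t$ restricts to a well-defined meromorphic function $\Psi$ on $Y_1\cup Y_2$, which is a unit at the two CM points and at their images under $\sigma$.

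If $F\ne\Q$, then $Y$ is compact. Otherwise its Baily--Borel boundary has codimension at least $2$. In both cases $\Psi$ is a rational function, determined on each component by its divisor up to a constant.

We claim that $\dv\Psi$ is the restriction of a divisor defined over $F$. One contribution is the pullback of the $\Q$-rational divisor $S-\dv t$. By \eqref{eq:Sl}, the other is the restriction to $\D(U)\times\{h\}$ of
\[
\sum_{\lambda}\Big[c_{hf}(\lambda)v(\lambda)-\sum_\ell e_\ell\mathbf 1_{K\lambda_\ell}(h^{-1}\lambda)\Big]\D_\lambda .
\]
The terms on each line in $U^\perp$ cancel, because $h$ fixes that line and the line is orthogonal to $z$. Write any other vector as $\lambda=u+y$, with $0\ne u\in U$ and $y\in U^\perp$. Then $\D_\lambda$ meets $\D(U)$ only if $Q_F(u)$ is totally positive, in which case it cuts out the divisor orthogonal to $u$ with multiplicity one.

The pairs $(Q_F(u),y)$ that occur have bounded denominators, and $Q(u)+Q(y)$ is bounded. So they are finite in number. By Witt's theorem, $v(\lambda)$ depends only on the pair. For a fixed pair, the bracket is a $\Q$-valued Schwartz function of $h^{-1}u$. The sum is thus a finite combination of Kudla's weighted special divisors, which are defined over $F$ \cite{Kudla}. This proves the claim.

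Consequently $\Psi^\sigma/\Psi$ is constant on $Y_2$, where $\Psi^\sigma=\sigma\circ\Psi\circ\sigma^{-1}$. Now pass to the level induced by $K(m)$, define $Y_1,Y_2$ as before, and pull back $\mathscr K_m$. On this pullback $w_m$ is meromorphic and $w_m^m=\Psi$, so $w_m$ is rational. The quotient $w_m^\sigma/w_m$ is $\mu_m$-invariant, and its $m$-th power is constant. So it is constant on $Y_2$. By \eqref{eq:shimura}, its values at $\sigma[z,1]$ and $\sigma[z',1]$ are the $m$-th components of the two defects.
\end{proof}

\subsection{Chains of CM points}\label{subsec:chain}
Put $d=[F:\Q]$. We use the following form of the Hasse--Minkowski theorem: over a number field, one nondegenerate quadratic space embeds in another if it does so at the real places and the codimension is at least $3$.

\begin{proposition}[Connectedness]\label{prop:chain}
Let $V'$ have signature $(n',2)$ and dimension at least $6d+3$. Any two embeddings $T\to V'$ whose CM points lie in the same component are joined by a chain of adjacent embeddings.
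\end{proposition}
\begin{proof}
Write $\sim$ for the equivalence relation generated by adjacency. It is preserved by isometries. We first show that, given $\iota$ and a positive $y\in V'$, there is $\iota_2\sim\iota$ with image orthogonal to $y$.

Embed the trace form of a totally positive $F$-space of dimension $4$ in $\iota(T)^\perp$. Adding $\iota(T)$ gives an $F$-subspace $U_1$. By weak approximation, choose $g\in\SO_F(U_1)$ close to $1$ at the given real place, and, at each other real place, close to a rotation that makes the plane $\iota(T)$ orthogonal to $y$. Then $\iota_1:=g\iota$ is adjacent to $\iota$.

Write $y=u+y'$ with $u\in\iota_1(T)$ and $y'\perp\iota_1(T)$. The real number $Q_F(u)$ is at most $0$, and by the choice of $g$ its other conjugates have sum less than $Q(y)$. Thus $Q(y')>-Q_F(u)$. Choose a totally positive $a\in F$ with
\[
\tr a=Q(y'),\qquad a>-Q_F(u).
\]
Take a totally positive $F$-space of dimension $4$ containing a vector of norm $a$. Embed its trace form in $\iota_1(T)^\perp$. By Witt's theorem, we may send that vector to $y'$. Adding $\iota_1(T)$ gives an $F$-subspace $U_2$ of dimension $6$ that contains $y$, and $Q_F(y)=Q_F(u)+a$ is totally positive.

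The complement of $Fy$ in $U_2$ has dimension $5$, so it receives an $F$-linear isometric embedding $\iota_2$ of $T$. Composing with complex conjugation on $E$ if necessary, we put $z_{\iota_2}$ in the component of $z_\iota$. Then $\iota_2$ is adjacent to $\iota_1$, as required.

The reflection $R_y$ fixes $\iota_2$, so $R_y\iota\sim\iota_2\sim\iota$. By Witt's theorem, it remains to show that reflections in positive vectors generate $\mathrm O(V')(\Q)^+$. A reflection in a negative vector swaps the components. So it suffices to treat a product $R_xR_{x'}$ with $x,x'$ negative. By inserting $R_{x''}^2$, with $x''$ negative and close to a general isotropic vector, we may assume that $x,x'$ span a nondegenerate indefinite plane. A rotation of that plane equals $R_yR_{y''}$ with $y$ any chosen positive vector in it. Since the product preserves components, $y''$ is positive too.
\end{proof}

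\subsection{Vanishing of the defect}\label{subsec:kill}
For an $F$-subspace $U$ and $a\in F$, put $q^U_a(\lambda):=\tr(aQ_F(\lambda_U))$, where $\lambda_U$ is the orthogonal projection to $U$. Write $q_a^\iota$ when $U=\iota(T)$. Diagonalizing $E^1$ shows that its invariant polynomials are generated by the $q_a^\iota$ and the linear forms $(x,\cdot)$ with $x\perp\iota(T)$.

Let $\mathscr F_k(\iota)$ be the span of the products
\[
Q^c\,q^\iota_{a_1}\cdots q^\iota_{a_{k'}}\,(x,\cdot)^s,\qquad k'\le k,\quad x\perp\iota(T),\quad 2c+2k'+s=r .
\]
These spaces exhaust the invariants of degree $r$, and $\mathscr F_{-1}=0$. We have
\[
(\nabla q^\iota_a,\nabla q^\iota_{a'})=2q^\iota_{aa'},\qquad(\nabla q_a^\iota,x)=0,
\]
and $(\nabla Q,\nabla\,\cdot\,)$ is Euler's operator. So the Laplacian does not increase the number of factors $q_a^\iota$, and harmonic projection preserves $\mathscr F_k(\iota)$. The passage from $V$ to $V^\sharp$ preserves it too, since $Q_V=Q_{V^\sharp}-Q_W$. We extend $\dd(\iota,\cdot\,;f)$ to all invariants of degree $r$ by harmonic projection, so that it kills multiples of $Q$.

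\begin{proposition}\label{prop:zero}
The defect $\dd(\iota,v;f)$ vanishes for all $V$, $f$, $\iota$, and $v$.
\end{proposition}
\begin{proof}
Assume this for $v\in\mathscr F_{k-1}(\iota)$ and all $V,f,\iota$. We prove it for $\mathscr F_k$.

\emph{Step 1.} Suppose that $\dim V\ge6d+5$. Fix a component $\D^+$ and $a_1,\dots,a_k\in F$, and put $s=r-2k$. For a positive $x\in V$, choose $\iota:T\to x^\perp$ with $z_\iota\in\D^+$, and set
\[
\beta(x):=\dd\big(\iota,\ q^\iota_{a_1}\cdots q^\iota_{a_k}(x,\cdot)^s;\ f\big).
\]
This is independent of $\iota$. Indeed, let $\iota,\iota'$ be adjacent through $U\subset x^\perp$. The difference $q_a^U-q_a^\iota$ is a polynomial on $\iota(T)^\perp$. So, by induction, we may replace every $q^\iota_a$ by $q_a^U$, and similarly for $\iota'$. Proposition \ref{prop:rigid} then shows that the two defects agree. Proposition \ref{prop:chain}, applied to $x^\perp$, gives the independence.

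\emph{Step 2.} The map $\beta$ is a polynomial. On a positive definite rational plane, we can use one $\iota$ for all $x$, so there $\beta$ is a homogeneous polynomial of degree $s$. Given a real positive vector $x_0$, choose a rational basis of $V$ each member of which spans a positive definite plane with $x_0$. On the rational points of a small box around $x_0$, the map $\beta$ has degree at most $s$ in each coordinate separately. By interpolation, it is a polynomial on the box. Since the set of real positive vectors is connected, these polynomials coincide.

\emph{Step 3.} By \eqref{eq:transport}, $\beta$ is invariant under an arithmetic subgroup. Composing with linear forms $\Omega\to\Q$ and using Zariski density, we see that it is invariant under $\SO(V)(\Q)$. Therefore
\begin{equation}\label{eq:inv}
\dd(\gamma\iota,\gamma v;f)=\dd(\iota,v;f)\qquad\text{for }\gamma\in\SO(V)(\Q)^+,\ v\in\mathscr F_k(\iota).
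\end{equation}
Unlike \eqref{eq:transport}, this identity keeps $f$ fixed.

\emph{Step 4.} Now let $V$ be arbitrary, and let $v\in\mathscr F_k(\iota)$ be harmonic. By repeated use of Lemma \ref{lm:dstab}, we may assume that $V$ is large. With $\gamma$ as in Lemma \ref{lm:stab}(b), formulae \eqref{eq:transport} and \eqref{eq:inv} on $V^\sharp$ give
\[
\dd(\iota,v;f)=\dd(\iota,v;f_1)-\dd(\iota,v;\gamma f_1)=\dd(\iota,v;f_1)-\dd(\gamma^{-1}\iota,\gamma^{-1}v;f_1)=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rec}]
Let $n\ge5$. Take any integral structure of level $K$, apply Lemma \ref{lm:galois} at one neat sublevel, and enlarge $\widehat P$ accordingly. This choice involves no CM point, and later shrinking of the level leaves $\widehat P$ unchanged. For $z\notin\mathscr Z(f)$, we can take $t=1$. The component $m=1$ of Proposition \ref{prop:zero} is then \eqref{eq:rec}.

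For $n<5$, do the same for $f^\sharp$ at a level containing $K$, and restrict the integral structure to $V$. By Lemma \ref{lm:stab}(a), the function $t$ for $f^\sharp$ restricts to a $\Q$-rational unit at $[z,1]$. At both $[z,1]$ and its conjugate, $w_1$ is $\exp\langle I_f,v\rangle_z$ divided by the value of that unit. So \eqref{eq:rec} follows again.
\end{proof}

\section{Green--Mellit values on modular curves}\label{sec:GM}

We resume the notation of the introduction. For CM points $z_1,z_2$, put $E=\Q(\sqrt{D_1},\sqrt{D_2})$, and let $H$ be the field of definition over $E$ of their images on $Y_0(N)$.

\begin{theorem}[Green--Mellit values]\label{thm:modular}
Eichler lifts exist at all CM points, are unique up to polynomials as in \textup{(E2)}, and satisfy $\re\widehat G=G$. There are an integer $M\ge1$, depending only on $f_0$, and a choice of these lifts with all periods in $\frac{2\pi i}M\Z[z]$, such that for every regular CM pair:
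\begin{itemize}
\item[\textup{(a)}] the number $\alpha(z_1,z_2)=\exp\big[M|D_1D_2|^{j/2}\widehat G(z_1,z_2)\big]$ is independent of the branch, depends only on the images of $z_1,z_2$ on $Y_0(N)$, and lies in $H^\times$;
\item[\textup{(b)}] $\alpha(z_1,z_2)^\sigma=\alpha(z_1^\sigma,z_2^\sigma)$ for all $\sigma\in\Aut(\C/E)$.
\end{itemize}
\end{theorem}

\begin{corollary}[Mellit's conjecture]\label{cor:mellit}
Let $\Gamma\subset\mathrm{PSL}_2(\Z)$ have finite index and no nonzero cusp forms of weight $2j+2$. Define $G$ and $\widehat G$ as above, with $c_1=1$ and with $\gamma$ running over the preimage of $\Gamma$ in $\SL_2(\Z)$. Then $\exp\big[|D_1D_2|^{j/2}\widehat G(z_1,z_2)\big]$ is algebraic for any two $\Gamma$-inequivalent CM points.
\end{corollary}

\begin{remark}
The discriminants need not be fundamental or coprime, and the two quadratic fields may coincide. We do not determine the least $M$, and our method does not give the prime factorization of $\alpha$, for which see \cite{BLY}.
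\end{remark}

\subsection{Eichler lifts from signature $(2,2)$}
Take $r=2j$ and $V=M_2(\Q)$ with $Q=\det$. The lattice $R_N$ has level $N$ and square discriminant, so $\Gamma_0(N)$ fixes $\mathbf 1_{\widehat R_N}$ in the Weil representation. Summing the translates of $f_0\cdot\mathbf 1_{\widehat R_N}$ over $\Gamma_0(N)\backslash\SL_2(\Z)$ gives a vector-valued form $f$ with
\[
c_f(\gamma)=c_{\det\gamma}\mathbf 1_{R_N}(\gamma).
\]
A form of negative weight is determined by its polar part, and the space of such forms has a rational basis \cite{McGraw}. So $f\in\mathscr M(V)$.

Identify $\HH^2$ with a component of $\D$ by
\[
Z=\begin{pmatrix}z_1&-z_1z_2\\1&-z_2\end{pmatrix},\qquad(\gamma,Z)=z_1(cz_2+d)-(az_2+b).
\]
Then $P$ consists of the rational polynomials of degree at most $2j$ in each variable. The group $\mathscr G=\{(g_1,g_2)\in\GL_2^2\mid\det g_1=\det g_2\}$ acts on $V$ by $x\mapsto g_1xg_2^{-1}$. Its Shimura variety of level $K_0=\mathscr G(\A)\cap(\widehat R_N^\times)^2$ is $Y_0(N)^2$.

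Apply Theorem \ref{thm:rec} at a level containing the image of $K_0$. Choose $M_0$ with $M_0P_1\subset\Z[z_1,z_2]$. Then $I:=I_{f,1}$ is invariant of weight $(-2j,-2j)$ under $\Gamma_0(N)^2$, modulo $2\pi iM_0^{-1}\Z[z_1,z_2]$. For a CM point $z_2$, define
\begin{equation}\label{eq:J}
J(z):=\frac{\{I(z,\cdot\,),q_2^j\}(z_2)}{(2j)!},\qquad M:=M_0\,(2j)!\,(j!)^2 .
\end{equation}
Property (E2) is clear, with periods in $\frac{2\pi i}M\Z[z]$. Since $q_2^j$ vanishes to order $j$ at $z_2$, at most $j$ derivatives of $I$ occur in \eqref{eq:J}. Also $\{(\cdot-x)^{2j},\psi\}=(2j)!\,\psi(x)$ when $\deg\psi\le2j$, so
\[
\{(\gamma,Z)^{2j},q_2^j\}=(2j)!\,q_\gamma(z_1)^j .
\]
Thus \eqref{eq:local} gives (E1). Property (E3) follows from the next lemma and Cauchy's estimates in $z_2$.

\begin{lemma}[Behavior at the cusps]\label{lm:cusp}
The form $\partial_{z_1}^{2j+1}I$, of weight $2j+2$ in $z_1$, decays exponentially as $z_1$ tends to a cusp, locally uniformly in $z_2$.
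\end{lemma}
\begin{proof}
Translating $f$ by $\SL_2(\Z)\times1$, it suffices to treat the cusp $\infty$ for an arbitrary $f\in\mathscr M(V)$. On $\D(V^\sharp)$, use the coordinates
\[
Z=\begin{pmatrix}z_1&Q(\zeta)-z_1z_2\\1&-z_2\end{pmatrix}+\zeta,\qquad\zeta\in W_\C .
\]
Since $Z$ has degree $1$ in $z_1$, the function $A:=\partial_{z_1}^{2j+1}I_{f^\sharp}$ is single-valued. If the matrix part of $\lambda\in V^\sharp$ has bottom row $(c,d)=0$, then $(\lambda,Z)$ is independent of $z_1$, and $\lambda$ contributes no pole to $A$.

If $\lambda\perp Z$ and $e$ is real and isotropic, the Cauchy--Schwarz inequality on the positive space $z^\perp$ gives
\[
(\lambda,e)^2\le\frac{4Q(\lambda)|(e,Z)|^2}{|(Z,\overline Z)|}.
\]
Take for $e$ the two matrix units in the top row. We see that $(c,d)=0$ for every singular vector $\lambda\perp Z$ once $\im z_1$ is large, locally uniformly in $(z_2,\zeta)$. So $A$ is holomorphic there, and it has an expansion $\sum_kA_k(z_2,\zeta)e^{2\pi ikz_1/h}$ for some period $h$.

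For $\mu$ in a suitable lattice, $A$ is invariant under $\zeta\mapsto\zeta+\mu$ and under
\[
(z_1,\zeta)\mapsto\big(z_1+(\mu,\zeta)+Q(\mu)z_2,\ \zeta+\mu z_2\big).
\]
So $A_k$ is an entire theta function of $\zeta$ of index $k/h$, and it vanishes for $k<0$.

Now $A|_{\zeta=0}=\partial_{z_1}^{2j+1}I_f$. Continuing $I_f$ from $z_1$ to $z_1+h$ changes it by some $p\in2\pi iP$, and $hA_0(z_2,0)=\partial_{z_1}^{2j}p$. Thus $A_0(z_2,0)$ is a polynomial of degree at most $2j$. It is also invariant of weight $-2j$ under a subgroup of finite index, so it is zero.
\end{proof}

\subsection{Real parts and reciprocity}

\begin{proof}[Proof of Theorem \ref{thm:modular}]
We have constructed Eichler lifts. The difference of two lifts is an Eichler integral of a cusp form with purely imaginary periods. By the Eichler--Shimura isomorphism, it is a polynomial. This polynomial is invariant modulo $2\pi i\Q[z]$. Since there are no nonzero invariant polynomials, it lies in $2\pi i\Q[z]$.

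For the real part, we argue as in \cite[Chapter 1]{Mellit}. Put $q_{[z]}(u):=(u-z)(u-\overline z)/(2\im z)$, so that $q_1=|D_1|^{1/2}q_{[z_1]}$, and set
\[
\Phi(z):=(j!)^{-2}\re\{J,q_{[z]}^j\}(z).
\]
By (E2), $\Phi$ is single-valued and invariant. The bracket is a constant multiple of the $j$-fold Maass derivative of $J$, so $y^2(\partial_x^2+\partial_y^2)\Phi=j(j+1)\Phi$.

If $\gamma z_2=w$ and $\det\gamma=m$, then $q_\gamma=m|D_2|^{1/2}q_{[w]}$. Moreover $\{q_{[w]}^j,q_{[w]}^j\}=(j!)^2$. So (E1) gives
\[
\Phi(z)=|D_2|^{j/2}\sum_{\gamma z_2=w}c_{\det\gamma}(\det\gamma)^j\log|z-w|+O(1)
\]
near $w$. At a cusp, (E2) and (E3) show that $J$ is the sum of a constant, a polynomial with imaginary coefficients, and an exponentially small term. Hence $\Phi=O(y^{-j})$ there. The function $|D_2|^{j/2}G(z,z_2)$ has the same eigenvalue and singularities, and it also tends to zero at the cusps. By the maximum principle, the two functions agree. This proves $\re\widehat G=G$.

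Now let $z=(z_1,z_2)$ be a regular CM pair, so that $z\notin\mathscr Z(f)$. The space $V$ is free of rank one over $\Q(\sqrt{D_1})\otimes\Q(\sqrt{D_2})$. Taking for $T$ the factor that acts on the line $z$, we have $z=z_\iota$, with CM field $E$. Define $v$ by
\[
\langle p,v\rangle:=M_0\big\{\{p,q_2^j\},q_1^j\big\},\qquad p\in P,
\]
where the inner bracket acts on the second variable. This class is integral on $\widehat P$. It is Hodge at $z$, because the stabilizers of $z_1,z_2$ in $\SL_2(\mathbb R)$ fix $q_1,q_2$. At $z$, the double bracket involves at most $2j$ derivatives of $p$. Hence, by \eqref{eq:Ghat} and \eqref{eq:J},
\[
\alpha(z_1,z_2)=\exp\langle I_{f,1},v\rangle_z .
\]
This is independent of the branch and invariant under $\Gamma_0(N)^2$.

Let $\sigma\in\Aut(\C/E)$. On $Y_0(N)^2$, we have $\sigma[z,1]=[z,h]$, where $h$ is an adelic point of the stabilizer of $z$ in $\mathscr G$. By functoriality of the reciprocity map, we may take its image as $\iota(s_\sigma)$. Write $h=\gamma k$ with $\gamma\in\mathscr G(\Q)$ of positive determinant and $k\in K_0$. Then $z^\sigma=\gamma^{-1}z$.

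Let $\GL_2$ act on quadratic polynomials so as to preserve discriminants. The element $h$ fixes $(q_1,q_2)$, so $\gamma^{-1}(q_1,q_2)=k(q_1,q_2)$. This is therefore the pair of primitive positive polynomials of $z^\sigma$, and $\gamma^{-1}v$ is the class attached to it. Theorem \ref{thm:rec} yields
\[
\alpha(z)^\sigma=\exp\langle I_{f,\gamma},v\rangle_z=\exp\langle I_{f,1},\gamma^{-1}v\rangle_{\gamma^{-1}z}=\alpha(z^\sigma).
\]
This is (b). In particular, $\alpha(z)$ is fixed by $\Aut(\C/H)$, which completes (a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mellit}]
Put $k=j+1$. Since $\mathrm{PSL}_2(\Z)$ has no cusp forms of weight $2k$, we have $k\in\{2,3,4,5,7\}$. Let $\epsilon_2,\epsilon_3,\epsilon_\infty$ count the elliptic points and cusps of $\Gamma$. The dimension formula forces genus zero and
\[
\lfloor k/2\rfloor\epsilon_2+\lfloor2k/3\rfloor\epsilon_3+(k-1)\epsilon_\infty=2k-1 .
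\]
The index is $3\epsilon_2+4\epsilon_3+6\epsilon_\infty-12$. Up to conjugacy, the solutions give the groups $\Gamma_0(N)$ with $N\le4$, the group $\Gamma(2)$, and the normal subgroup of index $p$ for
\[
(p,k)\in\{(2,2),\ (2,4),\ (3,3)\}.
\]
Theorem \ref{thm:modular} covers $\Gamma_0(N)$, with $f_0=e^{-2\pi i\tau}+O(1)$. It also covers $\Gamma(2)$, which is conjugate to $\Gamma_0(4)$ in $\GL_2(\Q)$.

In the remaining cases, equip $M_2(\Q)$ with the form $\det/p$ and the lattice $pM_2(\Z)$, whose discriminant group is $M_2(\mathbb F_p)$. For a nontrivial character $\chi$ of $\SL_2(\mathbb F_p)$, let $\varphi_\chi$ be its extension by zero to $M_2(\mathbb F_p)$. Up to scalars, this is the only function with its equivariance under $\SL_2(\mathbb F_p)^2$, because the character is nontrivial on the stabilizer of any matrix of determinant other than $1$. So $\varphi_\chi$ spans a line that is stable under the Weil representation. The translation $\tau\mapsto\tau+1$ acts on it by $e^{2\pi i/p}$, so the character of this line is that of $\eta^{24/p}$.

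Multiply $\sum_{\chi\ne1}\varphi_\chi$ by $E_4/\eta^{12}$, $1/\eta^{12}$, or $1/\eta^8$ in the three respective cases. This gives $f\in\mathscr M(V)$ with
\[
c_f=p\,\mathbf 1_{\pm\Gamma}-\mathbf 1_{\SL_2(\Z)}.
\]
Formula \eqref{eq:J} and Lemma \ref{lm:cusp} apply to $I_f$, the rescaled form contributing only a rational factor. So an Eichler lift for $\Gamma$ is a rational combination of the resulting function and an Eichler lift for $\mathrm{PSL}_2(\Z)$. Theorems \ref{thm:rec} and \ref{thm:modular} show that the CM values of both exponentiate to algebraic numbers.
\end{proof}

\end{document}
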